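# Incremental Maximum Flow and Minimum-Cost Flow in Polylogarithmic Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that maintains a $(1-\epsilon)$-approximate maximum $s$-$t$ flow in a directed, capacitated $n$-vertex graph under $m$ arc insertions in $\tilde O((m+n)/\epsilon)$ total time. It follows from an algorithm that detects, in $\tilde O(m+n)$ total time, the first insertion after which there is a flow of cost at most a given threshold. Both algorithms work against adaptive adversaries. The best published bounds for these problems lose a factor $m^{o(1)}$.

Our data structure sets aside a small part of the capacity of each edge and keeps using it after the edge has changed. This yields a sparsifier hierarchy in which the total number of updates decreases from each level to the next.

## 1 Introduction

Maximum flow and minimum-cost flow can be solved in $m^{1+o(1)}$ time [CKL+22]. In undirected graphs, approximate maximum flow takes $\tilde O(m)$ time [She13, Pen16], where $\tilde O$ hides polylogarithmic factors. In the *incremental* setting, the arcs arrive one at a time and an answer is required after each arrival. Maintaining an exact maximum flow then needs polynomial update time under the OMv conjecture [HKNS15, Dah16]. One therefore asks for an approximation, or for the moment at which the optimum crosses a threshold.

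There are two lines of work on this problem. The first combines continuous optimization with dynamic data structures for finding cycles [BLS23, BCK+24, CKL+24, KMPS26]. It handles directed graphs with capacities and costs, and its best update time is $\exp(O(\log^{20/21}m\log\log m))$. The second uses augmenting paths [GH23, GHRS25]. Goranci, Henzinger, Räcke and Sricharan [GHRS25] obtain total time $\tilde O(m+nF^*/\epsilon)$ in undirected, uncapacitated graphs, where $F^*$ is the final flow value. This is polylogarithmic per update if the graph is dense or the flow is small. Their work leaves open the general case of the question that they pose.

> *Can a $(1-\epsilon)$-approximate maximum flow be maintained under insertions, on every graph, in polylogarithmic time per update?*

We show that it can, even with directions and capacities. Throughout, all input numbers are polynomially bounded integers.

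**Theorem 1.** *For any $\epsilon\in(0,1)$, there is a randomized algorithm that explicitly maintains a $(1-\epsilon)$-approximate maximum $s$-$t$ flow in a directed, capacitated $n$-vertex graph under $m$ arc insertions in total time $\tilde O((m+n)/\epsilon)$. It succeeds with high probability, even against an adversary that sees its internal state.*

Theorem 1 follows from an exact result with costs.

**Theorem 2.** *Fix vertex demands and a threshold $F$. There is a randomized algorithm that processes $m$ insertions of arcs with capacities and costs in total time $\tilde O(m+n)$. It outputs a feasible integral flow of cost at most $F$ as soon as one exists. It succeeds with high probability, even against an adversary that sees its internal state.*

By the reductions in [CKL+24], Theorem 2 also gives polylogarithmic amortized update time for incremental cycle detection. For fixed $\epsilon$, it gives the same for $(1+\epsilon)$-approximate directed $s$-$t$ shortest paths and weighted bipartite matching. Our bounds count arithmetic operations, and the exponent of the logarithm is a large constant.

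| Directed | Capacities | Amortized update time | Reference |
|---|---|---|---|
| Yes | No | $m^{1/2+o(1)}\epsilon^{-1/2}$ | [GH23] |
| Yes | Yes | $n^{1/2+o(1)}\epsilon^{-1}$ | [BLS23] |
| No | Yes | $m^{o(1)}\epsilon^{-3}$ | [BCK+24] |
| Yes | Yes | $e^{O(\log^{167/168}m\log\log m)}\epsilon^{-1}$ | [CKL+24] |
| Yes | Yes | $e^{O(\log^{20/21}m\log\log m)}\epsilon^{-1}$ | [KMPS26] |
| No | No | $\tilde O(1+nF^*m^{-1}\epsilon^{-1})$ | [GHRS25] |
| Yes | Yes | $\tilde O(\epsilon^{-1})$ | Theorem 1 |

*Table 1: Incremental $(1-\epsilon)$-approximate maximum flow, for $m\ge n$.*

### 1.1 Technical Overview

We start from the approach of [CKL+22, BLS23]. Each edge has a gradient and a length. A data structure either finds a cycle whose gradient is large compared with its length, or certifies that there is none. Pushing flow around such cycles changes the edges, so the data structure must be fully dynamic. Known constructions alternate vertex and edge sparsification. Each level loses a factor in accuracy and multiplies the number of updates, which causes the $m^{o(1)}$ overhead.

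**Reserves.** We let the data structure keep a small *reserve* of the capacity of each edge, even after that edge has been replaced. All auxiliary edges are built from reserves, so they can carry flow regardless of later updates. Each auxiliary edge is a *spring*: its gradient changes with its flow, and it breaks only after a large gain in the objective. Breaks are therefore rare. The price is that the flow on an arc is only known approximately. Section 3 gives an outer method that tolerates this.

**Mass.** The *mass* of an edge is its capacity times its length. Each stage of our hierarchy turns $A$ insertions into $A/L^8$ insertions of edges that are $L^5$ times heavier, where $L$ is polylogarithmic. A stage loses a factor $L$ in accuracy. However, pushing flow on heavier edges gains more, so the next stage can afford to be $L$ times more accurate.

**Vertex sparsification.** The first half of a stage follows the ball-and-pivot sparsifier of [ASZ20]. As in [KMPS26], a cycle is either tested inside a small ball or projected onto pivots. An ordinary vertex may have too little capacity to serve as a pivot. Our pivots are mostly centers of stars that replace expanders, as in [GRST21].

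**Edge sparsification.** The second half must absorb a long stream of light edges while emitting few heavy ones. It builds stars on stars, with doubly exponentially growing sizes. There are $O(\log\log n)$ ranks, so a constant loss per rank is affordable; this principle also underlies [ASZ20, FNP23].

Two obstacles arise. First, standard expander decompositions lose a polylogarithmic factor. We use expanders whose conductance depends on their size, in the spirit of [KS96], and a star that loses more skips correspondingly many ranks. Second, a vertex may have many edges that all lead to different stars. We either merge such edges into one heavy edge, or pair two of them to make progress at a higher rank.

## 2 Preliminaries

### 2.1 Graphs and flows

**Flows.** For a flow $f$ on oriented edges, $\operatorname{div}f(v)$ is the inflow minus the outflow at $v$. For a potential $y$, let $\nabla y(u,v)=y(v)-y(u)$. Then $\nabla y\cdot f=y\cdot\operatorname{div}f$. A circulation is a flow with divergence zero.

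**Conductance.** In an undirected multigraph, $\operatorname{vol}(S)$ is the sum of the degrees in $S$, and $\partial S$ is the set of edges leaving $S$. The graph has conductance at least $\phi$ if $|\partial S|\ge\phi\min(\operatorname{vol}(S),\operatorname{vol}(\bar S))$ for all $S$.

**Model.** Capacities and absolute costs are at most $U$, and $m,U\le n^{O(1)}$. We assume that $n$ exceeds a large constant. We also assume that $m\ge n$ is known, since we can restart whenever the number of arcs doubles. Real arithmetic, including $\exp$, $\log$ and square roots, has unit cost.

**Notation.** Let $\lambda=\lceil\log^3n\rceil$. We write $x\lesssim y$ for $x\le\lambda^{O(1)}y$. We use a parameter $L=\lambda^c$, where $c$ is a large integer constant. *Exponents hidden in $\lesssim$ and $\lambda^{O(1)}$ never depend on $c$.* We may thus assume that $x\lesssim y$ implies $x\le Ly/4$. The algorithm creates $\tilde O(m)\le2^\lambda$ objects in total.

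### 2.2 Links, springs and faces

**Definition 3 (Link).** A *link* is an oriented edge with a cost $g\in\mathbb R$, a capacity $\kappa>0$ and a length $\ell$ that is a power of two. It can carry any flow $x\in[-\kappa,\kappa]$ at cost $gx$. Its *mass* is $\kappa\ell$. Reversing a link negates its cost.

**Definition 4 (Sound operation).** An operation consumes some links and creates others, possibly with one new vertex. It is *sound* if the following holds. Every feasible flow on the created links with divergence zero at the new vertex can be replaced by a feasible flow on the consumed links, with the same divergence and no larger cost.

The following operations are sound, whatever lengths we give to the new links.

- *Split* the capacity of a link among parallel links of the same cost, or throw part of it away.
- *Concatenate* a walk of links of equal capacity, adding their costs.
- *Merge* parallel links of equal capacity, adding their capacities and averaging their costs.

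**Definition 5 (Spring and wire).** A *spring* is a link that is never consumed. It has a stiffness $\Gamma\ge1/4$ and a flow $x$, initially zero. It *stores* $\Gamma\ell x^2/(2\kappa)$, and its *energy* is this amount plus $gx$. Its *tension* is the derivative of its energy,
$$\gamma=g+\Gamma\ell x/\kappa .$$
A spring *breaks*, and is removed, when $|x|\ge\kappa/2$. It then stores at least $\Gamma\kappa\ell/8$. A spring that is removed for any reason keeps its flow forever.

A *wire* is a spring together with a parallel link of the same cost and length, called its *reserve*. A data structure that receives a wire owns its reserve. It may remove the wire, in which case we say that it *discards* the wire.

To *build* a link of length $\ell$ and mass $M$ along a walk of wires, we split off capacity $M/\ell$ from each reserve and concatenate. This takes mass $M\ell_e/\ell$ from each wire $e$ of the walk.

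**Definition 6 (Face).** For a walk $P$ of springs, let $\gamma(P)$ be the signed sum of their tensions. A *face* is a designated closed walk $P$ of springs. It is *$\eta$-quiet* if $|\gamma(P)|\le\eta\max_{e\in P}\ell_e$. A face disappears when one of its springs is removed. A potential $y$ is *$\xi$-accurate* on a set of springs if $|\gamma_e-\nabla y(e)|\le\xi\ell_e$ for each of them that has not been removed.

Flows on springs change only through the following *push*.

**Lemma 7.** *Suppose that a face with $k$ springs, counted with multiplicity, is not $\eta$-quiet, where $\eta\le1/8$. Sending $\delta=\eta k^{-2}\min_e(\kappa_e/\Gamma_e)$ units around it, in the direction of negative tension, respects the capacities. It lowers the total energy by at least $\frac12\eta^2k^{-2}\min_e(\kappa_e\ell_e/\Gamma_e)$.*

*Proof.* Each flow changes by at most $k\delta\le\kappa_e/2$. Let $\ell$ be the largest length on the face. The energy changes by at most
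$$-\delta\eta\ell+\tfrac12\delta^2k^2\ell\max_e(\Gamma_e/\kappa_e)=-\tfrac12\delta\eta\ell. \qquad∎$$

The *released energy* $\mathcal R$ is the total decrease caused by pushes, plus the total amount stored in broken springs.

**Lemma 8.** *Suppose that all other links come from the reserves of some input wires by sound operations. Then there is a feasible circulation on the springs and reserves of the input wires that agrees with the flows on these springs and costs at most $-\mathcal R$.*

*Proof.* The flows on all springs ever created form a circulation. Its cost is the total energy minus the total amount stored, which is at most $-\mathcal R$. Give flow zero to all other unconsumed links, and undo the operations in reverse order. When an operation is undone, its new vertex is incident only to the links that it created, so Definition 4 applies. ∎

### 2.3 Known tools

**Fact 9 (Trimming [SW19]).** *Let $A$ be a vertex set in a graph with $m$ edges. Suppose that $|\partial A|\le\phi\operatorname{vol}(A)/10$, and that $|\partial S|\ge\phi\operatorname{vol}(S)$ for all $S\subseteq A$ with $\operatorname{vol}(S)\le\operatorname{vol}(A)/2$. In time $O(m\log m/\phi^2)$, one can find $A'\subseteq A$ with $\operatorname{vol}(A')\ge\operatorname{vol}(A)-4|\partial A|/\phi$ that induces a graph of conductance at least $\phi/6$.*

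**Fact 10 (Routing in expanders [She13]).** *In a graph with $m$ edges and conductance $\phi$, any demand can be routed with at most twice the optimal congestion in time $m\cdot\operatorname{poly}(\log m,1/\phi)$.*

**Fact 11 (Flow rounding [KP15]).** *In time $O(m\log n)$, a circulation can be rounded to an integral circulation of no larger cost, with each value rounded to its floor or its ceiling.*

## 3 Incremental Minimum-Cost Flow

This section proves Theorems 1 and 2. Let $\beta=2^{-11}$ and $N=m\lambda^2$. We use the following data structure, which is constructed in Section 4.

**Theorem 12 (Spring system).** *There is a data structure that receives up to $N$ input wires online. Each has a length in $[2^{-\lambda},2^\lambda]$, a spring of mass $\beta$ and stiffness $1/4$, and a reserve of mass $\beta^2$. The data structure uses only sound operations and pushes. Until $\mathcal R$ first exceeds $N$, the following hold with high probability.*

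1. *It discards at most $N/4$ input wires.*
2. *Whenever it is idle, there is a $\frac14$-accurate potential for the input wires.*
3. *Its total time, including one computation of the circulation of Lemma 8, is $\tilde O(N)$.*

We first consider circulations, with an integer threshold $-mU^2\le F<0$. Let $\zeta=1/(12m^2U^2)$. The algorithm maintains a circulation $f$ with $-\zeta<f_e<u_e$, where $u_e$ is the capacity of $e$. New arcs start with $f_e=0$.

The algorithm works in phases, and $f$ is fixed within a phase. With $c$ denoting the cost vector, set
$$r_e^+=u_e-f_e,\qquad r_e^-=f_e+\zeta,\qquad \hat c=\frac{3N}{c\cdot f-F}\,c .$$
A phase looks for a circulation $\Delta$ that improves $f$. It keeps upper bounds $h_e^+$ on $\Delta_e$ and $h_e^-$ on $-\Delta_e$, both initially zero.

Let $\psi(z)=e^z$ for $z\ge0$ and $\psi(z)=1-\ln(1-z)$ for $z<0$. Define
$$z_e^\pm=\frac{h_e^\pm}{r_e^\pm},\qquad p_e^\pm=\frac{\psi'(z_e^\pm)}{r_e^\pm},\qquad z_e=\max(z_e^+,z_e^-),\qquad Z=\sum_e\exp(z_e).$$

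**Algorithm 1: one phase.**

1. If $c\cdot f\le F+1/2$, round $f$ by Lemma 16 and stop. Otherwise start a new spring system.
2. Whenever an arc $e$ has no wire, insert one. Its cost is $g_e=\hat c_e+p_e^+-p_e^-$. Its length $\ell_e$ is $p_e^++p_e^-$ rounded up to a power of two.
3. When the wire of $e$ breaks or is discarded with flow $x$, *retire* it: add $x+\beta^2/\ell_e$ to $h_e^+$, and add $-x+\beta^2/\ell_e$ to $h_e^-$.
4. As soon as $\mathcal R\ge\beta N/64$ or $Z>N$, retire all remaining wires. Compute the circulation of Lemma 8, and let $\Delta_e$ be its total flow on the wires of $e$. Add $\Delta/(2\ln 2N)$ to $f$ and start a new phase.
5. When every arc has a wire and the system is idle, answer "no" and wait for the next arc.

### 3.1 Running time

**Lemma 13.** *Suppose that all $r_e^\pm\ge2^{-\lambda/2}$. Then the phase meets the requirements of Theorem 12. If it ends, then*
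$$-r_e^-\ln2N\le\Delta_e\le r_e^+\ln2N\quad\text{for all }e,\qquad\text{and}\qquad\hat c\cdot\Delta\le-\beta N/128.$$

*Proof.* A broken input wire stores at least $\beta/32$, so at most $N/2$ wires break before Step 4 applies. At most $N/4$ are discarded, and at most $m$ are present. Hence fewer than $N$ wires are inserted. We always have $h_e^++h_e^-\ge0$, so $z_e\ge0$. Wires are inserted only while $Z\le N$, so their lengths are in the required range.

Consider the retirement of a wire of $e$ with flow $x$. Let $x'$ be the flow that Lemma 8 puts on its reserve. Since $|x'|\le\beta^2/\ell_e$, Step 3 ensures that $\Delta_e\le h_e^+$ and $-\Delta_e\le h_e^-$ at the end of the phase.

The retirement changes $h_e^\pm$ by at most $2\beta/\ell_e$. It therefore changes $z_e^\pm$ by at most $2\beta/\psi'(z_e^\pm)$, and $z_e$ by at most $2\beta$. So $\exp(z_e)\le2N$ at the end, which gives the bounds on $\Delta_e$.

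The function $1/\psi'$ is 1-Lipschitz. This implies
$$\psi(z+\delta)\le\psi(z)+\psi'(z)\delta+(\psi'(z)\delta)^2\qquad\text{if }|\psi'(z)\delta|\le1/2 .$$
Let $\Psi_e=\psi(z_e^+)+\psi(z_e^-)$. The retirement increases $\Psi_e$ by at most $(p_e^+-p_e^-)x+5\beta^2$. Hence $\hat c_e(x+x')$ plus this increase is at most $g_e(x+x')+6\beta^2$. Summing over all wires and using Lemma 8 gives
$$\hat c\cdot\Delta+\sum_e\Psi_e\le2m+6\beta^2N-\mathcal R .$$

The smaller of $z_e^\pm$ is at least $-2^\lambda z_e$, because $h_e^++h_e^-\ge0$. Thus
$$\Psi_e\ge\exp(z_e)-z_e-\lambda\ge\tfrac12\exp(z_e)-\lambda,$$
and therefore
$$\hat c\cdot\Delta\le(\lambda+2)m+6\beta^2N-\mathcal R-Z/2 .$$
Each of the first two terms is at most $\beta N/256$. After the final retirements, $\mathcal R\ge\beta N/64$ or $Z\ge N/2$. The claim follows. ∎

**Lemma 14.** *There are $O(\log^2n)$ phases, and they take $\tilde O(m)$ time in total.*

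*Proof.* By Lemma 13, a phase multiplies $c\cdot f-F$ by at most $1-\Omega(1/\log n)$, and at worst halves each $r_e^\pm$. The gap $c\cdot f-F$ starts at no more than $mU^2$, and we stop once it is at most $1/2$. During the first $O(\log^2n)$ phases, $r_e^\pm\ge\zeta2^{-O(\log^2n)}\ge2^{-\lambda/2}$. So Lemma 13 applies to every phase, and Theorem 12 bounds the time. ∎

### 3.2 Correctness

**Lemma 15.** *When Algorithm 1 answers "no", every feasible circulation $f^*$ has cost greater than $F$.*

*Proof.* Let $y$ be a $\frac14$-accurate potential. Since $|\gamma_e-g_e|\le\ell_e/4$, we have $|g_e-\nabla y(e)|\le\ell_e/2\le p_e^++p_e^-$. That is,
$$-2p_e^+\le\hat c_e-\nabla y(e)\le2p_e^- .$$
Also $-r_e^-\le f_e^*-f_e\le r_e^+$, and $p_e^\pm r_e^\pm\le\exp(z_e)$. Therefore
$$\hat c\cdot(f^*-f)=(\hat c-\nabla y)\cdot(f^*-f)\ge-2Z>-3N .$$
By the definition of $\hat c$, this says that $c\cdot f^*>F$. ∎

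**Lemma 16.** *If $c\cdot f\le F+1/2$, we can compute a feasible integral circulation of cost at most $F$ in time $O(m\log n)$.*

*Proof.* Subtract $3mU^2$ from the cost of each arc with $f_e<0$. The modified cost of $f$ is at most $F+3/4$. Fact 11 gives an integral circulation of modified cost at most $F$. If it had flow $-1$ on some arc, its modified cost would be at least $2mU^2$. So it is feasible, and its true and modified costs agree. ∎

*Proof of Theorem 2.* For circulations, combine Lemmas 14–16. For a demand vector $b$, we may assume $|F|\le mU^2$. Add one vertex, with an arc to each supply vertex $v$ and an arc from each demand vertex $v$. These arcs have capacity $|b_v|$ and cost $-3mU^2$. An integral circulation has cost at most $F-3mU^2\|b\|_1$ exactly when it saturates the new arcs and has cost at most $F$ on the others.

Random bits are used only inside calls to Lemma 26. They are drawn after the input of the call is fixed, so the adversary may see the internal state. ∎

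*Proof of Theorem 1.* Give all arcs cost zero, and add an arc from $t$ to $s$ with cost $-1$ and capacity $mU$. If the maintained flow has value $F_0$, run Theorem 2 with threshold $-(\lfloor F_0/(1-\epsilon)\rfloor+1)$. While the answer is "no", the maintained flow is $(1-\epsilon)$-approximate. When a flow is returned, adopt it and restart on the current graph. There are $O(\epsilon^{-1}\log n)$ restarts. ∎

## 4 The Spring System

This section proves Theorem 12. The system is a chain of *stages*. Each stage consists of a vertex sparsifier followed by an edge sparsifier. We set
$$q=L^{18},\qquad w=\frac1{L^2q},\qquad\nu=q^{-8},\qquad\tau=\frac{L^6}{\nu}.$$
All lengths will lie in $[2^{-\lambda},2^{O(\lambda^2)}]$, so there are $O(\lambda^2)$ distinct lengths.

The sparsifiers work in atomic steps. When a spring is removed, everything that depends on it is removed at once. Insertions and repairs are queued. The next two lemmas are proved in Sections 5 and 6, and their bounds hold after every step.

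**Lemma 17 (Vertex sparsification).** *There is a data structure that receives at most $A$ wires with reserves of mass $\mu$, and emits* light wires *with springs and reserves of mass $\nu\mu$. It extends the range of lengths upwards by a factor of at most $2^{\lambda+2}$.*

*Suppose that it has emitted $X$ light wires on $n'$ vertices, that $D'$ of them were discarded, and that at most $K$ of the springs it created have broken. Let $D$ be the number of input wires that it has discarded, and let $W=A+K+\nu X/w$.*

1. *We have $X-D'\lesssim q^6W$, $\ n'\lesssim A/q^{1/2}+W/q^{3/2}$, and $D\lesssim w(qA+W)$.*
2. *Suppose that it is idle, its faces are $(\eta/q^2)$-quiet, and the light wires have a $\xi$-accurate potential. Then the input wires have a $\lambda^{O(1)}(\xi+\eta)$-accurate potential.*
3. *Its time is $q^{O(1)}(W+X)$. Each face has at most $q^2$ springs, and each spring lies on at most $q^6$ faces. The springs it creates have mass between $\nu\mu$ and $\mu$.*

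**Lemma 18 (Edge sparsification).** *There is a data structure that receives light wires with reserves of mass $M_0$, which may be removed at any time. It emits* heavy wires *of the same lengths, with springs and reserves of mass $\gtrsim\tau M_0$.*

*Suppose that it has received $X$ light wires on $n'$ vertices. Suppose also that at most $K$ of the springs it created have broken or were discarded by the next stage. Let $T=X/4+\lambda^{O(1)}\tau(n'+K)$.*

1. *It has discarded at most $T$ light wires and emitted at most $T/\tau$ heavy wires.*
2. *Suppose that it is idle, its faces are $\eta$-quiet, and the heavy wires have a $\xi$-accurate potential. Then the light wires have a $\lambda^{O(1)}(\xi+\eta)$-accurate potential.*
3. *Its time is $\lesssim\tau T$. Each face has $\lesssim1$ springs, and each spring lies on $\lesssim\tau$ faces. The springs it creates have mass between $M_0/\lambda^{O(1)}$ and $\tau M_0$.*

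We first show that a stage reduces the number of insertions.

**Lemma 19.** *Let a stage receive at most $A$ wires with reserves of mass $\mu$, and let $Y=A/L^9$. Suppose that at most $Y$ of the springs it created have broken, and at most $Y$ of its heavy wires were discarded. Then it has discarded at most $A/L$ input wires and emitted at most $A/L^8$ heavy wires. Their reserves have mass at least $L^5\mu$. Its time is $L^{O(1)}A$.*

*Proof.* Apply both lemmas with $K=2Y$. Since $D'\le T$,
$$X\le X/4+\lambda^{O(1)}\big(\tau(n'+Y)+q^6A+q^6\nu X/w\big).$$
Here $q^6\nu/w=L^2/q$ and $q^6A\le\tau Y$. We absorb the terms in $X$ and get $X\lesssim\tau(n'+Y)$.

Next, $\nu\tau/w=q^{3/2}/L$, so $W\lesssim A+q^{3/2}(n'+Y)/L$. Lemma 17 now gives $n'\lesssim Y+n'/L$, and hence $n'\lesssim Y$. It follows that
$$T/\tau\lesssim Y,\qquad D\lesssim wqA+wq^{3/2}Y/L\lesssim A/L^2 .$$
The heavy reserves have mass $\gtrsim\tau\nu\mu=L^6\mu$. All claims follow, since $L$ dominates the hidden factors. ∎

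*Proof of Theorem 12.* Stage $k\ge0$ has parameters
$$A_k=N/L^{8k},\qquad Y_k=A_k/L^9,\qquad\mu_k=\beta^2L^{5k},\qquad\eta_k=L^{-k-2}/q^2 .$$
Its heavy wires are the input of stage $k+1$, with their reserves cut down to mass $\mu_{k+1}$. A spring of mass $M$ created by stage $k$ gets stiffness $8N/(Y_kM)$, which is at least 1. Whenever a face of stage $k$ is not $\eta_k$-quiet, we push on it.

*Counting.* A broken spring created by stage $k$ stores at least $N/Y_k$. So at most $Y_k$ of these break while $\mathcal R\le N$.

We claim that stage $k$ emits at most $A_{k+1}$ wires and discards at most $A_k/L$. Consider the first step that violates the claim, and let $k$ be its stage. At that moment, stage $k$ has received at most $A_k$ wires, and stage $k+1$ has discarded at most $A_{k+1}/L=Y_k$. This contradicts Lemma 19. The claim proves item 1. It also shows that at most $\lambda$ stages receive a wire, which gives the stated range of lengths.

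*Accuracy.* Suppose that the system is idle. We show by downward induction that the input of stage $k$ has an $L^{-k-1}$-accurate potential. This is trivial for an empty stage. If it holds for stage $k+1$, then Lemmas 17 and 18 give accuracy $\lambda^{O(1)}L^{-k-2}\le L^{-k-1}$ for stage $k$. The case $k=0$ is item 2.

*Time.* Every spring on a face of stage $k$ has mass at least $L^{5k-O(1)}$ and stiffness at most $L^{3k+O(1)}$. By Lemma 7, a push on such a face releases at least
$$L^{-2k}\cdot L^{5k}\cdot L^{-3k}\cdot L^{-O(1)}=L^{-O(1)},$$
independently of $k$. So there are $NL^{O(1)}$ pushes. After a push, we re-evaluate all faces that share a spring with the pushed face, in time $L^{O(1)}$. The remaining work is $\sum_kL^{O(1)}A_k=\tilde O(N)$. Undoing an operation takes time nearly linear in its size (Lemma 25 covers stars), which proves item 3. ∎

## 5 Vertex Sparsification

This section proves Lemma 17. Both sparsifiers create new vertices through the following structure, which we construct in Section 7.

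**Lemma 20 (Pool).** *Let $\tau\ge1$ be any integer and $q\ge\lambda$ any real number. A $(\tau,q)$-pool receives* pieces. *These are links of a common length and a common mass $M$, each between two distinct vertices. The pool must never hold more than $\tau$ pieces between the same two vertices.*

*After an insertion, it may turn sets of pieces into* stars *by sound operations. A star made from $m'$ pieces has a new center vertex. For each of its pieces and each endpoint $v$ of that piece, it has one link from $v$ to the center. This link is called a* unit. *It has the length of the pieces and mass $\Omega(M/\log_q^6(m'/\tau))$. The units at $v$ that have not been taken form the* supply *of $v$.*

1. *Every star has $m'\ge\tau q^{7/4}/4$.*
2. *Between insertions, every vertex set $S$ spans at most $2\lambda\tau q|S|$ pieces of the pool.*
3. *Suppose that pieces are inserted only between vertices without supply, and that they touch $n_0$ vertices in total. Then all but $O(\lambda^2\tau qn_0)$ of the inserted pieces have had a unit taken.*
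4. *The amortized time per piece is $\lambda^{O(1)}$.*

### 5.1 The data structure

Let $H$ be the graph of the current input wires, with lengths in the range $[\ell_{\min},\ell_{\max}]$. A *scale* is a power of two $R\in[\ell_{\min},2^{\lambda+1}\ell_{\max}]$. For each scale $R$, we keep a $(1,q)$-pool whose pieces have length $2R$ and mass $w\mu$.

**Anchors.** A vertex $v$ may have one *anchor*. This is a wire made from a unit, with half of the mass in its spring and half in its reserve. Its head is the *pivot* of $v$, and its length is denoted by $\alpha(v)$. Without an anchor, $\alpha(v)=\infty$.

Once $v$ has been an endpoint of $q$ input wires, it is *promoted*. From then on $\alpha(v)=0$, its pivot is $v$ itself, and its anchor is the empty walk.

An input wire is discarded, and an anchor is removed, as soon as half of its reserve has been used.

**Balls.** A vertex is *$R$-free* if $\alpha(v)>2R$. A wire is *eligible* at scale $R$ if it has length at most $R$ and both of its endpoints are $R$-free. We keep a graph $J_R$ on the $R$-free vertices. Each eligible wire is either in $J_R$ or waiting, and a wire that stops being eligible leaves $J_R$ at once.

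Let $B_R(u)$ be the ball of radius $R$ around $u$ in $J_R$. We maintain the invariant $|B_R(u)|\le Q:=Lq$. By symmetry, each vertex then lies in at most $Q$ balls of scale $R$.

A waiting wire $e$ is added to $J_R$ if this preserves the invariant. Otherwise there are $Q+1$ vertices at pairwise distance at most $2R$ in $J_R+e$. We then take one of the following steps, and try again if $e$ is still eligible.

- If one of these vertices has supply in the pool of scale $R$, one of its units becomes its new anchor.
- Otherwise, by Lemma 20(2), two of these vertices are not joined by a piece of that pool. Build a piece along a shortest path between them, and insert it.

**Faces and light wires.** For each ball $B_R(u)$, we keep a shortest-path tree. Let $T_u(v)$ be its path from $u$ to $v$. Every other wire of $J_R$ inside the ball closes a cycle with this tree, and this cycle is a *local face*.

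A *test walk* of scale $R$ has one of two forms:

- a single wire of $H$ of length $R$;
- a walk $e,T_u(v),e'$, where $v\in B_R(u)$ and $e,e'$ are wires of $H$ of length at most $R$.

For every test walk whose ends $x,x'$ have finite $\alpha$, we keep a light wire between their pivots. Its length is $\max(R,\alpha(x),\alpha(x'))$. It is built along the test walk extended by the two anchors, and it forms a face with this extended walk.

The light wire is removed when its test walk or one of the two anchors changes. It is rebuilt whenever it is missing. No single step takes more than half of any reserve, so all these constructions are possible.

### 5.2 Analysis

**Lemma 21.** *Items 1 and 3 of Lemma 17 hold.*

*Proof.* An anchor has a reserve of mass $\gtrsim w\mu$, and a light wire takes mass at most $4\nu\mu$ from anchors. So $\lesssim K+\nu X/w$ anchors break or are used up. Between two such losses at a vertex, each new anchor lowers $\alpha$. There are at most $2A$ vertices and $\lesssim1$ scales. Hence $\lesssim W$ anchors are created.

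Units are taken only for anchors. By Lemma 20(3), the number of pieces is $\Pi\lesssim qA+W$. Every pivot is a star center or a promoted vertex, so
$$n'\le4\Pi/q^{7/4}+2A/q\lesssim A/q^{1/2}+W/q^{3/2}.$$
A piece takes total mass at most $w\mu$ from input wires, and a light wire takes at most $6\nu\mu$. Thus
$$D\le2(w\Pi+6\nu X)\lesssim w(qA+W).$$

Call an insertion into $H$, a removal from $H$, or a change of some $\alpha(v)$ an *event*. There are $\lesssim W$ events. Since $\alpha$ changes only at vertices of degree at most $q$, each event concerns at most $q$ wires.

At each scale, an event causes at most one addition to or deletion from $J_R$ for each of these wires. This changes at most $2Q$ trees, each with $O(Qq^2)$ test walks and local faces. In addition, each of the wires is the first or last wire of $O(Qq)$ test walks per scale. So an event causes $\lesssim q^3Q^2\le q^6$ light wires to be built. Every other light wire replaces a broken or discarded one. This proves the bound on $X$.

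The same counts bound the number of faces on a spring, and a face has $O(Q)$ springs. An attempt to add a wire to $J_R$ takes time $q^{O(1)}$, using searches that stop after $Q+1$ vertices. Each failed attempt creates an anchor or a piece. This gives the time bound. ∎

**Lemma 22.** *Item 2 of Lemma 17 holds.*

*Proof.* Write $\ell(P)$ for the total length of a walk $P$. We use the negative-cycle criterion for difference constraints. It suffices to show that $|\gamma(C)|\lesssim(\xi+\eta)\ell(C)$ for every simple cycle $C$ of $H$.

Let $y$ be $\xi$-accurate on the light wires. If $\alpha(x)<\infty$, let $\bar y(x)$ be the value of $y$ at the pivot of $x$, minus the tension of its anchor. The *error* of a walk $P$ from $x$ to $x'$ is $|\gamma(P)-\bar y(x')+\bar y(x)|$. By its face, a test walk has error at most $(\xi+\eta)\max(R,\alpha(x),\alpha(x'))$.

Let $P$ be a simple path or cycle in $J_R$ from $u$ to $v$ with $\ell(P)\le R$. It has at most $Q$ wires, all inside $B_R(u)$. Summing their local faces gives
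$$|\gamma(P)-\gamma(T_u(v))|\le\eta R. \tag{1}$$

For a subpath $P$ of $C$, let $R(P)$ be $\ell(P)$ rounded up to a power of two. No wire is waiting, so if all vertices of $C$ are $R(C)$-free, then (1) proves the claim. Otherwise, view $C$ as a path that starts and ends at a vertex with $\alpha\le4\ell(C)$.

Call a subpath $P$ *clear* if its interior vertices are $R(P)$-free. Suppose that $P$ is clear and that its ends $x,x'$ have finite $\alpha$. Either $P$ is a single wire, or (1) applies to it after we delete its first and last wire. Comparing with a test walk shows that its error is at most
$$O(\xi+\eta)\big(\ell(P)+\alpha(x)+\alpha(x')\big).$$

We split $C$ recursively into clear subpaths. If $P$ is not clear, consider its interior vertices that are not $R(P)$-free. Cut $P$ at the last of them up to its midpoint and at the first of them after its midpoint, where these exist. The middle part is clear, and each outer part has length at most $\ell(P)/2$. Each cut vertex has $\alpha\le4\ell(P)$.

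The recursion has depth $\lesssim1$, and the paths at one depth are edge-disjoint. So the values of $\alpha$ at all cut vertices sum to $\lesssim\ell(C)$. Now add the errors of the clear subpaths. The values of $\bar y$ cancel, and the claim follows. ∎

Lemma 17 follows from Lemmas 21 and 22.

## 6 Edge Sparsification

This section proves Lemma 18. We run a separate copy of the construction for each length. This only multiplies the term in $n'$ by $\lambda^{O(1)}$. We describe one copy, in which all links have the same length.

### 6.1 The data structure

**Ranks.** Let $C_0$ be a large absolute constant, and set
$$d=\lceil\log_{3/2}\lambda\rceil,\qquad\omega_i=100^{i+1},\qquad\Lambda=\lambda^3\omega_d,$$
$$q_i=(4\Lambda)^{4(3/2)^i},\qquad M_i=M_0/C_0^i,\qquad\sigma=M_d/(4\Lambda).$$
Since $d=O(\log\lambda)$, we have $\omega_d,\Lambda,q_0\lesssim1$ and $\sigma\gtrsim M_0$.

The endpoints of light wires have rank 0. The vertices of rank $i$ share a $(\tau,q_i)$-pool with pieces of mass $M_i/2$. When this pool makes a star from $m'$ pieces, the center gets the largest rank $j$ such that
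$$\tau\Lambda q_j\le m'. \tag{2}$$

Lemma 20(1) gives $j>i$, and $m'\le2^\lambda$ gives $j\le d$. Moreover, $m'/\tau<\Lambda q_{j+1}\le q_{j+2}$, so $\log_{q_i}(m'/\tau)\le(3/2)^{j-i+2}$. For large $C_0$, the units of this star therefore have mass at least $M_j$.

**Objects.** For $i\le j$, let $M(i,j)=(1-\frac i{2d})M_j\ge M_j/2$. A link that has more mass than required below is cut down.

- A vertex of rank $i$ has one *bag* for each $j>i$. It holds links of mass $M(i,j)$ from this vertex to vertices of rank $j$.
- An *uplink* from rank $i$ to rank $j$ is a wire with a spring of mass $\sigma$ and a reserve of mass $M(i+1,j)$. It is *open* until it is removed, its reserve is taken, or it has been used in $\Lambda$ faces of light wires.
- Each pair of vertices of equal rank has a *bundle* of pieces.
- A *bridge* is a heavy wire between two vertices of equal rank. It comes with a parallel link, its *stock*, which is not passed to the next stage. It is *open* until it is removed or has been used in at least $\tau\Lambda$ faces.
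- A *trunk* is a heavy wire between vertices of different ranks.

A spring that stops being open without being removed stays on its existing faces.

**Algorithm 2: edge sparsification.**

**Place**$(e)$. Start with the two endpoints of $e$, and repeat the following for as long as they are distinct and a move is possible. If their ranks differ, move the lower one along one of its open uplinks. If their ranks are equal and both have an open uplink, move both.

Let $u,v$ be the final vertices. Let $P$ be the walk from $u$ to $v$ through these uplinks and $e$. If $u=v$, make $P$ the face of $e$. Otherwise, name the vertices so that $\operatorname{rank}(u)\le\operatorname{rank}(v)$ and $u$ has no open uplink. To *spend* $P$ is to discard $e$, take all reserves on $P$, and concatenate them. Apply the first case that holds.

1. The ranks differ. Spend $P$ and call Bag at $u$ on the result.
2. The vertex $u$ has supply. Call Bag at $u$ on one of its units, and restart Place$(e)$.
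3. The vertex $v$ has supply. Spend $P$, extend the result by a unit of $v$, and call Bag at $u$.
4. An open bridge joins $u$ and $v$. Together with $P$, it forms the face of $e$.
5. Otherwise, spend $P$ and call Deposit on the result.

**Bag** (at $u$, on a link leaving $u$). Add the link to the appropriate bag. If this bag now has $\tau$ links, with heads $v_1,\dots,v_\tau$, apply the first case that holds.

1. Some $v_k$ has supply. Remove its link, extend it by a unit of $v_k$, and call Bag at $u$.
2. Some $v_k\ne v_1$ has no open bridge to $v_1$. Remove the links to $v_1$ and $v_k$, concatenate them, and call Deposit.
3. Otherwise, empty the bag as follows. For each $k$, take mass $\sigma$ from link $k$. If $v_k\ne v_1$, extend it to $v_1$ with mass $\sigma$ from the stock of the bridge. Merge these $\tau$ links into a trunk from $u$ to $v_1$. The rest of link $k$ becomes an uplink. Its *support face* consists of the uplink, the bridge (if any), and the trunk.

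**Deposit** (on a piece between two vertices of rank $i$). If the pool of rank $i$ holds fewer than $\tau$ pieces between the two vertices, insert the piece there. Otherwise add it to their bundle. When the bundle has $\tau$ pieces, merge them. Split off a bridge of total mass $\tau\sigma$, and keep the rest as its stock.

The mass $\tau\sigma$ of a heavy wire is divided equally between its spring and its reserve. We call Place for every new light wire, and again whenever its face disappears. An uplink is removed when its support face disappears.

### 6.2 Analysis

**Lemma 23.** *Algorithm 2 always has the mass that it needs, and it meets the hypotheses of Lemma 20. Every vertex has at most $\tau$ open uplinks.*

*Proof.* Let $i=\operatorname{rank}(u)$ in Place. If the two ranks are equal, all uplinks on $P$ have heads of rank at most $i$. So all reserves on $P$ have mass at least $M_i/2$. This suffices for a piece of rank $i$, and for any bag of $u$.

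Now let $j=\operatorname{rank}(v)>i$. Suppose that the last uplink on the side of $v$ starts at rank $i'$. When it was followed, the other end either had a larger rank or moved up as well. Hence $i'<i$. The reserve of this uplink has mass $M(i'+1,j)\ge M(i,j)$. All other uplinks on $P$ have heads of rank at most $i$.

A unit with a head of rank $j$ has mass at least $M_j$, and so does every bag link with a head of smaller rank. So all extensions by units are possible. Case 2 of Bag is possible because $M(i,j)\ge M_j/2$. Case 3 is possible because $M(i,j)-M(i+1,j)\ge2\sigma$. A stock has mass at least $(2\Lambda-1)\tau\sigma$, and its bridge is used in at most $(\Lambda+1)\tau$ faces.

Deposit is called only on two distinct vertices of equal rank that have no supply and no open bridge between them. Finally, Place calls Bag at $u$ only when $u$ has no open uplink. Such a call reaches case 3 of Bag at most once. ∎

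*Proof of Lemma 18.* For item 2, let $y$ be $\xi$-accurate on the heavy wires. The support faces show that $y$ is $(2\xi+\eta)$-accurate on the uplinks. The face of a light wire has at most $2d$ uplinks and one bridge. So $y$ is $O(d)(\xi+\eta)$-accurate on the light wires.

For item 1, call each invocation of Bag or Deposit a *move*, and let $T_0$ be the number of moves. Every discard causes a move. Every heavy wire uses up the links added by $\tau$ moves. It therefore suffices to show that $T_0\le T$.

We give a *value* to some of the objects.

- A bag link or an open uplink from rank $i$ to rank $j$ has value $2\omega_i+2\omega_{j-1}\le4\omega_{j-1}$.
- A piece inserted into the pool of rank $i$ has value $\omega_i$ until one of its units is taken.

Let $\Phi$ be the total value. The walk $P$ has at most two uplinks for each head rank. So those with heads of rank at most $i$ have total value at most $8\sum_{j=1}^i\omega_{j-1}\le\omega_i/10$. The following table bounds the change of $\Phi$ in a move, including the objects consumed to make its link.

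| Move | Increase of $\Phi$ is at least |
|---|---|
| Bag at rank $i$, from case 1 of Place | $2\omega_i-2\omega_{i-1}-\omega_i/10$ |
| Bag at rank $i$, from case 2 or 3 of Place | $4\omega_i-\omega_i-\omega_i/10$ |
| Bag, after extending a link with a head of rank $j$ | $2\omega_j-2\omega_{j-1}-\omega_j$ |
| Deposit into the pool of rank $i$ | $\omega_i-\omega_i/10$ |
| Deposit into a bundle at rank $i$ | $-\omega_i/10$ |

The first row uses $i'<i$ from the proof of Lemma 23. The last two rows also cover case 2 of Bag, whose two links have total value at most $8\omega_{i-1}$.

In the first four rows, the increase is at least 1. The first $\tau$ bundle moves of a vertex pair are preceded by $\tau$ pool moves of the same pair. Match them with each other. Each matched pair of moves raises $\Phi$ by at least 2.

Call all other bundle moves *late*. Call an uplink *lost* if it stops being open without its reserve being taken. Then
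$$T_0\le\Phi+\omega_d\,(\#\text{late moves}+\#\text{lost uplinks}). \tag{3}$$

We first bound the second term. Each late move can be charged to the previous bridge of its pair, which is no longer open. Each bridge is charged at most $\tau$ times.

Each of the $K$ broken or discarded springs removes at most $2\tau\Lambda$ uplinks and at most $2\tau\Lambda^2$ faces of light wires. So at most $X+2\tau\Lambda^2K$ faces of light wires are ever created. There are also at most $T_0$ support faces. Hence the number of uses that count towards closing an uplink or a bridge is at most
$$I=(2d+1)(X+2\tau\Lambda^2K)+T_0 .$$
It takes $\Lambda$ uses to close an uplink, and $\tau\Lambda$ uses to close a bridge. Therefore
$$\#\text{late moves}+\#\text{lost uplinks}\le I/\Lambda+3\tau\Lambda K .$$

We next bound $\Phi$. A vertex has at most $d\tau$ bag links and $\tau$ open uplinks. Together with Lemma 20(3), this gives
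$$\Phi=O(\lambda^2\omega_d)\sum_v\tau q_{\operatorname{rank}(v)}.$$
The vertices of rank 0 contribute $\tau q_0n'$ to the sum. By (2), the star centers contribute at most $T_0/\Lambda$.

We substitute both bounds into (3) and use $\Lambda=\lambda^3\omega_d$. This gives
$$T_0\le O(1/\lambda)(X+T_0)+\lambda^{O(1)}\tau(n'+K),$$
and hence $T_0\le T$.

For item 3, each run of Place ends in a face or a move, and each move takes amortized time $\lesssim\tau$. The bounds on faces and masses hold by construction. ∎

## 7 Pools and Stars

This section proves Lemma 20 from the following two lemmas. All graphs in this section are loopless multigraphs with at most $2^\lambda$ edges, and $m$ denotes the number of edges of the graph at hand.

**Lemma 24.** *Let $q\ge\lambda$. Consider a graph with minimum degree at least $\tau q$ and at most $\tau$ edges between any two vertices. In time $\lesssim m$, with high probability, one can find edge-disjoint subgraphs that contain at least $m/2$ edges in total. Each of them has $m'\ge\tau q^{7/4}/4$ edges and conductance $\Omega(1/\log_q^6(m'/\tau))$.*

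**Lemma 25.** *Let $m$ links of capacity $\kappa$ form a graph of conductance at least $\phi\gtrsim1$. There is a sound operation that replaces them by $\deg(v)$ links from each vertex $v$ to a new center, each of capacity $\phi\kappa/16$. It can be performed and undone in time $\lesssim m$.*

*Proof of Lemma 20.* We keep the pieces in at most $2\lambda$ buckets, which are merged as in a binary counter [BS80]. This is also how expander decompositions are maintained in [BBP+22].

Whenever a bucket is formed, compute its largest subgraph of minimum degree at least $\tau q$. If this subgraph is nonempty, apply Lemma 24 to it, turn the resulting subgraphs into stars by Lemma 25, and repeat. The subgraph at least halves in each repetition, and each piece takes part in $O(\lambda)$ merges. This proves items 1 and 4, and the bound on the mass of a unit. Afterwards, a set $S$ spans at most $\tau q|S|$ pieces in each bucket, which proves item 2.

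For item 3, let $s_v$ be the last insertion at whose start $v$ had no supply. Consider a piece $\{u,v\}$ with $s_u\le s_v$, none of whose units has been taken. It was inserted no later than $s_u$. It cannot have entered a star before insertion $s_v$, since $v$ had no supply at that time. So the piece is in the pool during every insertion from $s_u$ to $s_v$, just before the stars of that insertion are formed.

Sort the vertices by $s_v$, and halve this order recursively. Consider a block $S$ of the recursion. All such pieces between the two halves of $S$ are in the pool at one common moment. By item 2, there are at most $2\lambda\tau q|S|+1$ of them. Summing over the $O(\lambda)$ levels of the recursion proves item 3. ∎

For Lemma 24, we need a Cheeger-type guarantee with no logarithmic loss. It is close to the spectral balanced separators of [OSV12], but it also identifies an expander. We prove it in Appendix A.

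**Lemma 26.** *There are absolute constants $C$ and $\theta_0>0$ with the following property. Let $G$ be a graph without isolated vertices, and let $\lambda^{-O(1)}\le\theta\le\theta_0$. In time $\lesssim m$, with failure probability at most $2^{-2\lambda}$, one can find one of the following:*

1. *a set $S$ with $\theta\operatorname{vol}(G)/C\le\operatorname{vol}(S)\le(1-1/C)\operatorname{vol}(G)$ and $|\partial S|\le C\sqrt\theta\operatorname{vol}(S)$;*
2. *an induced subgraph with at least $m/2$ edges and conductance at least $\theta/12$.*

*Proof of Lemma 24.* We split the edge set recursively into parts. A part with $k<\tau q$ edges is abandoned. To any other part, we apply Lemma 26 with $\theta=\theta_1/\log_q^6(k/\tau)$, where $\theta_1$ is a small constant.

In case 2, the expander is a finished part, and we recurse on the remaining edges. In case 1, we recurse on the edges that touch $S$ and on the other edges. For small $\theta_1$, both of these sets have $\Omega(\operatorname{vol}(S))=\Omega(\theta k)$ edges. So the recursion has depth $\lesssim1$, which gives the time bound.

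To show that most edges end in dense parts, consider the sum
$$\sum_{\text{parts }G'}\ \sum_v\deg_{G'}(v)\log\frac{\deg(v)}{\deg_{G'}(v)}, \tag{4}$$
which is initially zero. A split that separates $x_v$ of the $\deg_{G'}(v)$ edges at $v$ adds $\deg_{G'}(v)\,\mathrm H(x_v/\deg_{G'}(v))$ to it, where $\mathrm H$ is the binary entropy.

In case 2, the increase is at most $2k$, which is at most 4 per finished edge. In case 1, the vertices of $S$ contribute nothing. By concavity, the increase is at most
$$2k\,\mathrm H\Big(\frac{|\partial S|}{2k}\Big)=O\big(\sqrt\theta\log(1/\theta)\big)\operatorname{vol}(S)=O(\theta^{1/3})\operatorname{vol}(S).$$
We charge this to the smaller of the two new parts, at $O(\theta_1^{1/3})/\log_q^2(k/\tau)$ per edge. The part of an edge at least halves between two charges. So the total charge to one edge is at most
$$O(\theta_1^{1/3})\sum_{i\ge0}(1+i/\log q)^{-2}=O(\theta_1^{1/3})\log q .$$
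Hence (4) ends below $(m/32)\log q$.

Call an edge *bad* if one of its endpoints has degree less than $\tau q^{7/8}$ in its final part. A bad edge contributes at least $\frac18\log q$ to (4), so there are at most $m/4$ bad edges. The parts in which most edges are bad thus contain at most $m/2$ edges.

Consider any other part, with $m'$ edges. At least $m'/2$ of its edges join vertices of degree at least $\tau q^{7/8}$. There are at most $2m'/(\tau q^{7/8})$ such vertices, so
$$\frac{m'}2\le\frac\tau2\Big(\frac{2m'}{\tau q^{7/8}}\Big)^2 .$$
This gives $m'\ge\tau q^{7/4}/4$, so the part was not abandoned. It was finished inside a part with at most $2m'$ edges, which gives the bound on its conductance. ∎

*Proof of Lemma 25.* Scale so that $\kappa=1$, and let $g$ be the cost vector. For a demand $b$, write $\|b\|=\max_v|b_v|/\deg(v)$. We will find a potential $y$ and a circulation $f^\circ$ such that
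$$\|f^\circ\|_\infty\le2,\qquad g\cdot f^\circ\ge\tfrac12\|g-\nabla y\|_1. \tag{5}$$

We first show that this suffices. Give cost $-y(v)$ to the new links at $v$. A feasible flow on the new links, with divergence zero at the center, has a divergence $b$ with $\|b\|\le\phi/16$. Its cost is $y\cdot b$. By the max-flow min-cut theorem and Fact 10, we can route $b$ on the old links by a flow $f$ with $\|f\|_\infty\le1/8$. Then $f-f^\circ/4$ is feasible, and its cost is at most
$$y\cdot b+\tfrac18\|g-\nabla y\|_1-\tfrac14\,g\cdot f^\circ\le y\cdot b .$$

To obtain (5), we use a linear routing $\mathcal A$. It moves a demand $b$ by $O(\lambda/\phi^2)$ steps of the lazy random walk, and routes the remainder along a spanning tree. Each step has congestion at most $\|b\|$. By Cheeger's inequality, the remainder has $\ell_1$-norm at most $\|b\|$. So $\operatorname{div}\mathcal Ab=b$ and $\|\mathcal Ab\|_\infty\le\rho\|b\|$ for some $\rho\lesssim1$. Both $\mathcal A$ and its transpose can be applied in time $\lesssim m$.

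Let $y_0=\mathcal A^\top g$ and $r=g-\nabla y_0$. Then $r\cdot\mathcal Ab=0$ for all demands $b$. If $r=0$, take $y=y_0$ and $f^\circ=0$. Otherwise, consider the circulation $\operatorname{sign}(r)-\mathcal A\operatorname{div}\operatorname{sign}(r)$. It has congestion at most $\rho+1$, and its inner product with $r$ is $\|r\|_1$. Hence
$$\|r-\nabla y'\|_1\ge\|r\|_1/(\rho+1)\qquad\text{for all }y'.$$

Now run multiplicative weights [AHK12] over the potentials $\pm\rho\|r\|_1\mathbf 1_v/\deg(v)$. In round $i$, let $y_i$ be the current mixture, and let $f_i=\operatorname{sign}(r-\nabla y_i)$. The reward of a potential $y'$ is $y'\cdot\operatorname{div}f_i$, which has absolute value at most $\rho\|r\|_1$. After $O(\lambda\rho^4)$ rounds, the average regret is at most $\|r\|_1/(2\rho+2)$.

Let $\bar f$ be the average of the $f_i$. Let $\Theta=\min_i\|r-\nabla y_i\|_1$, attained in round $i^*$. Since $r\cdot f_i-y_i\cdot\operatorname{div}f_i\ge\Theta$ in every round,
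$$r\cdot\bar f-\rho\|r\|_1\|\operatorname{div}\bar f\|\ge\Theta/2 .$$
As $r\cdot\bar f\le\|r\|_1$, this implies $\|\operatorname{div}\bar f\|\le1/\rho$. So $f^\circ=\bar f-\mathcal A\operatorname{div}\bar f$ has congestion at most 2, and $g\cdot f^\circ=r\cdot\bar f\ge\Theta/2$. Thus (5) holds with $y=y_0+y_{i^*}$. ∎

## A Finding a Sparse Cut or an Expander

*Proof of Lemma 26.* Let $V$ be the vertex set, and write $\operatorname{vol}=\operatorname{vol}(G)$. We use the inner product $\langle x,x'\rangle=\sum_v\deg(v)x_vx'_v$. Let $\bar x$ be the degree-weighted mean of $x$.

Let $M$ be the lazy random walk operator minus the projection onto the constants. Then $0\preceq M\preceq I$, and
$$\|x\|^2-\langle x,Mx\rangle=\tfrac12\sum_{uv\in E}(x_u-x_v)^2+\operatorname{vol}\cdot\bar x^2 . \tag{6}$$
For $A\subseteq V$, let $M_A$ be $M$ with the rows and columns outside $A$ set to zero. Let $p=\lceil3\lambda/\theta\rceil$ and $\delta=10^{-5}$. Call a set $S$ *good* if
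$$|\partial S|\le\delta^{-1}\sqrt{12\theta}\operatorname{vol}(S)\qquad\text{and}\qquad\operatorname{vol}(S)\le(1-\delta)\operatorname{vol}.$$

**The algorithm.** Start with $A=V$, and run $\lambda^2$ rounds of the following steps.

1. Choose independent signs $\chi_v=\pm\deg(v)^{-1/2}$, and compute $x=M_A^p\chi$.
2. Let $S^+$ be the largest good set of the form $\{v:x_v>\sqrt s\}$ with $s>0$. Define $S^-$ in the same way for $-x$. Both are subsets of $A$, and they may be empty.
3. If one of them has volume at least $\theta\operatorname{vol}/100$, return it. Otherwise remove both from $A$.
4. If $V\setminus A$ now has volume at least $\theta\operatorname{vol}/100$, return it.

A set returned in Step 4 is a disjoint union of good sets and has volume at most $3\theta\operatorname{vol}/100$. So every returned set satisfies case 1 of the lemma.

**Progress.** Let $\mathrm{tr}$ be the trace of $M_A^{2p}$, and let $a_v$ be its diagonal entries. We claim that if $\|M_A\|>1-\theta$, then with probability at least $1/40$,
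$$\sum_{v\in S^+\cup S^-}a_v\ge\mathrm{tr}/48 .$$

The variable $\deg(v)x_v^2$ has mean $a_v$ and second moment at most $3a_v^2$. Call $v$ *visible* if this variable is at least $a_v/2$. By the Paley–Zygmund inequality, this has probability at least $1/12$. So with probability at least $1/24$, the visible vertices satisfy $\sum a_v\ge\mathrm{tr}/24$. By Markov's inequality, with probability at least $1/40$, both this and $\|x\|^2\le100\,\mathrm{tr}$ hold. Assume that they do.

Then $\|x\|^2\ge\mathrm{tr}/48\ge(1-\theta)^{2p}/48$. The component of $x$ in the eigenspaces of $M_A$ below $1-2\theta$ has squared norm at most $(1-2\theta)^{2p}|V|\le\theta\|x\|^2$. Hence $\langle x,Mx\rangle\ge(1-3\theta)\|x\|^2$. By (6),
$$\sum_{uv\in E}(x_u-x_v)^2\le6\theta\|x\|^2,\qquad\operatorname{vol}\cdot\bar x^2\le3\theta\|x\|^2 .$$

Integrate over $s>0$ and over both families of level sets. The volumes integrate to $\|x\|^2$. The boundary sizes integrate to at most
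$$\sum_{uv\in E}|x_u-x_v|(|x_u|+|x_v|)\le\sqrt{12\theta}\,\|x\|^2 .$$
So the level sets whose boundary is too large contribute at most $\delta\|x\|^2$ to the volume integral.

If a level set at height $s$ has volume greater than $(1-\delta)\operatorname{vol}$, then Cauchy–Schwarz gives
$$(1-\delta)\sqrt s\operatorname{vol}-\sqrt{\delta\operatorname{vol}}\,\|x\|\le\operatorname{vol}\cdot|\bar x|\le\sqrt{3\theta\operatorname{vol}}\,\|x\| .$$
For small $\theta_0$, this implies $s\operatorname{vol}\le2\delta\|x\|^2$. So these level sets contribute at most $2\delta\|x\|^2$.

All good level sets lie in $S^+\cup S^-$. Therefore
$$\sum_{v\notin S^+\cup S^-}\deg(v)x_v^2\le3\delta\|x\|^2\le300\delta\,\mathrm{tr}.$$
The visible vertices outside $S^+\cup S^-$ thus satisfy $\sum a_v\le600\delta\,\mathrm{tr}\le\mathrm{tr}/48$. This proves the claim.

For $A'\subseteq A$, apply Jensen's inequality $\langle u,M_Au\rangle^{2p}\le\langle u,M_A^{2p}u\rangle$ to an orthonormal eigenbasis of $M_{A'}$ supported on $A'$. This shows that the trace of $M_{A'}^{2p}$ is at most $\sum_{v\in A'}a_v$. So $\mathrm{tr}$ never increases, and each successful round multiplies it by at most $47/48$.

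The trace starts at no more than $2^{\lambda+1}$. It is at least $(1-\theta)^{2p}=2^{-O(\lambda)}$ as long as $\|M_A\|>1-\theta$. By a Chernoff bound, except with probability $2^{-2\lambda}$, the algorithm returns a set or ends with $\|M_A\|\le1-\theta$.

**The expander.** In the latter case, $|\partial A|\le\operatorname{vol}(V\setminus A)<\theta\operatorname{vol}/100$. Let $S\subseteq A$ with $c=\operatorname{vol}(S)/\operatorname{vol}(A)\le1/2$. The vector $x=\mathbf 1_S-c\mathbf 1_A$ has mean zero and $\|x\|^2\ge\operatorname{vol}(S)/2$. By (6),
$$\theta\operatorname{vol}(S)\le|\partial S|+c^2|\partial A|\le|\partial S|+\theta\operatorname{vol}(S)/2 .$$
So Fact 9 applies with $\phi=\theta/2$. It gives a set of volume at least $0.9\operatorname{vol}$ that induces a graph of conductance at least $\theta/12$. This graph contains at least $m/2$ edges, which is case 2 of the lemma. ∎
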